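\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsthm,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Convex hexahedral meshes with prescribed boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polyhedral ball bounded by an even number of convex quadrilaterals is shown to have a face-to-face dissection into convex combinatorial cubes that leaves the boundary undivided. This solves the hexahedral meshing problem for cells with planar faces. Quadratically many cubes suffice, which is the optimal order. For polyhedra of arbitrary topology we obtain a necessary and sufficient condition.
\end{abstract}

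A {\em solid} is a finite union of three-dimensional convex polytopes in $\R^3$ that is a connected manifold with boundary. A {\em quadrangulation} of the boundary of a solid $P$ is a finite set $\cQ$ of quadrilaterals with union $\partial P$, any two of which are disjoint or meet in a common face. Here a quadrilateral is a planar convex polygon with four angles smaller than $\pi$; adjacent quadrilaterals may be coplanar. A {\em cuboid} is a convex polytope that is combinatorially equivalent to the $3$-cube. A {\em mesh} of $P$ is a finite set of cuboids with union $P$, any two of which are disjoint or meet in a common face. We say that $\cQ$ {\em extends} to the mesh if the two-dimensional faces of the mesh in $\partial P$ are exactly the members of $\cQ$. Our purpose is to determine the quadrangulations that extend.

\begin{theorem}\label{mesh}
A quadrangulation $\cQ$ of the boundary of a solid $P$ extends to a mesh of $P$ if and only if
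\begin{itemize}
\item[\rm (i)] the number of quadrilaterals in $\cQ$ is even, and
\item[\rm (ii)] every cycle modulo $2$ of edges of $\cQ$ that vanishes in $H_1(P;\Z_2)$ has an even number of edges.
\end{itemize}
If $P$ is a ball, then {\rm (i)} alone is necessary and sufficient.
\end{theorem}

If curved cells are admitted, the corresponding statement is a theorem of topology. It is due to Thurston \cite{Thurston} and Mitchell \cite{Mitchell} for balls, and to Erickson \cite{Erickson}, who found condition (ii) in this form, for general solids. Eppstein \cite{Eppstein} showed that linearly many curved cells suffice for a ball. Explicit constructions in which the faces need not be planar were given by Carbonera and Shepherd \cite{CS} and by Verhetsel, Pellerin and Remacle \cite{VPR}.

Whether the cells can be taken to be convex polytopes is the geometric hexahedral meshing problem. It is discussed in \cite{BEE,Eppstein,Erickson}, and the question of planar faces is Problem~27 of the Open Problems Project \cite{TOPP}. To our knowledge it has remained open even for convex $P$. The standard test cases are Schneiders' pyramid, the octagonal spindle, and the bicuboids with a non-planar equator of Bern, Eppstein and Erickson \cite{BEE}. They have $16$, $8$ and $10$ quadrilaterals, so Theorem~\ref{mesh} applies to all of them. The closest earlier result that we know concerns convex polytopes whose quadrangulation has a plane of symmetry cutting no quadrilateral. These are meshed by the Hexhoop construction of Yamakawa and Shimada \cite{YS}, in the general form given to it by Schwartz and Ziegler \cite{SZ}.

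Theorem~\ref{mesh} can in turn be used to bound the number of cuboids. By a {\em triangulation} we always mean a simplicial complex with straight simplices.

\begin{theorem}\label{size}
There is an absolute constant $c$ with the following property. Let $\cQ$ satisfy {\rm (i)} and {\rm (ii)}, and let $P$ have a triangulation with $t$ tetrahedra whose boundary arises from $\cQ$ by drawing one diagonal in each quadrilateral. Then $\cQ$ extends to a mesh with at most $c\,t$ cuboids.
\end{theorem}

\noindent
For balls this gives a bound that depends on the number of quadrilaterals only.

\begin{corollary}\label{square}
If $P$ is a ball and $\cQ$ consists of an even number $n$ of quadrilaterals, then $\cQ$ extends to a mesh with $O(n^2)$ cuboids. The order $n^2$ cannot be improved.
\end{corollary}

\noindent
We do not compute $c$, and we give no bounds for the angles of the cuboids.

The approach resembles that of Ludwig and Reitzner \cite{LR}, who turned the topological theorem of Alexander and Newman into a theorem on straight simplices. In dimension three, their {\em elementary move} cuts a tetrahedron by a plane through an edge. They reduce their problem to a single simplex, and their main step is to shift the point at which a polytope is starred. Similar devices appear below, though not their theorem. We observe that the two halves of any elementary move become mirror images after a projective transformation. This allows the symmetric construction of \cite{SZ,YS} to be applied to solids without any symmetry.

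\section{Proof of Theorem \ref{mesh}}

Suppose that $\cQ$ extends to a mesh with $k$ cuboids and $m$ interior quadrilaterals. Then $6k=2m+|\cQ|$, which gives (i). A cycle that vanishes in $H_1(P;\Z_2)$ is a sum of boundaries of quadrilaterals of the mesh, which gives (ii). If $P$ is a ball, every cycle of edges of $\cQ$ is a sum of boundaries of members of $\cQ$, so (ii) always holds. It remains to show that (i) and (ii) are sufficient.

Convex hulls are denoted by square brackets. To {\em star} a set at a point $p$ is to dissect it into the pyramids with apex $p$ over its boundary faces. A {\em projective map} is always invertible and finite on the polytope to which it is applied. Such maps take cuboids to cuboids and meshes to meshes. The projective maps of a simplex onto itself that fix all vertices are given by positive {\em weights} at the vertices: the barycentric coordinates are multiplied by the weights and then normalized.

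Meshes will be assembled from meshes of convex blocks with disjoint interiors, where any two blocks meet in a union of faces common to both meshes. The result is again a mesh. Indeed, the intersection of two cuboids is a union of common faces, and since it is convex, it is empty or a single common face.

We need two subdivisions of a triangle into quadrilaterals. Let $[a,b,c]$ be an equilateral triangle with {\em base} $[b,c]$, and let $m$ be the midpoint of the base. Shrink the triangle by the factor $1/2$ about its centre, let $a',b',c',m'$ be the images of $a,b,c,m$, and then move $m'$ slightly towards $m$. The five quadrilaterals
$$[a',b',m',c'],\quad [a,b,b',a'],\quad [b,m,m',b'],\quad [m,c,c',m'],\quad [c,a,a',c']$$
form the {\em odd model}. For the {\em even model}, cut $[a,b,c]$ along $[a,m]$ and put an affine copy of the odd model with base $[a,m]$ into each half. This gives ten quadrilaterals. Both models are symmetric about $[a,m]$, and their only vertices on the boundary of the triangle are $a,b,c,m$.

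An odd or even {\em pattern} on a triangle with a distinguished base is the image of the odd or even model under a projective map that takes base to base. The image of $m$ is the {\em mark} of the pattern. Every relative interior point of the base is the mark of patterns of both parities. A pattern is {\em affine} if the map can be chosen affine.

If the mark is the midpoint of the base, the pattern arises from the affine one by weights that agree at the two ends of the base. Hence it is invariant under the affine reflection that exchanges these ends. If it is also even, the median to the base is a union of edges of the pattern.

Suppose that vertices are coloured black or white. An edge is {\em pure} if its ends have the same colour and {\em mixed} otherwise. A tetrahedron is {\em balanced} if it has two vertices of each colour. Each of its faces then has exactly one pure edge, which we take as the base. A {\em patterned tetrahedron} is a balanced tetrahedron with a pattern on each face, such that the two faces at a pure edge have the same mark. These patterns form a quadrangulation of its boundary. The theorem will be reduced to the following statement on a single tetrahedron.

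\begin{proposition}
If all four faces of a patterned tetrahedron are even, then its quadrangulation extends to a mesh with at most $1800$ cuboids.
\end{proposition}

\noindent
The point is that the four patterns need not come from one projective map of the tetrahedron.

The first lemma is the Hexhoop construction of \cite{SZ,YS}. We include a proof, which compares starrings at the two ends of a segment.

\begin{lemma}\label{mirror}
Let $K$ be a convex $3$-polytope and let $\cQ$ be a quadrangulation of $\partial K$. Suppose that $\cQ$ is invariant under reflection in a plane $H$ and that each member of $\cQ$ lies in one of the closed halfspaces bounded by $H$. Then $\cQ$ extends to a mesh with at most $3|\cQ|$ cuboids.
\end{lemma}

\begin{proof}
Write points as $(y,z)\in\R^2\times\R$, where $H=\{z=0\}$ and the origin is interior to $K$. Set $B=K\cap H$ and $K_+=K\cap\{z\ge0\}$, and let $\cQ_+$ consist of the members of $\cQ$ in $K_+$. Choose $h>0$ such that $q=(0,h)$ and $-q$ are interior to $K$. A prime denotes the image under the homothety with centre $q$ and ratio $\lambda<1$. We take $\lambda$ so close to $1$ that $-q$ is interior to $K'$. The polygon $B'$ lies at height $z_1=(1-\lambda)h$. Its central projection from $-q$ to $H$ is $\mu B$, where $\mu=\lambda/(2-\lambda)<\lambda$.

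For $F\in\cQ_+$, consider the two cuboids
\begin{equation}\label{layers}
[F,F'] \qquad\hbox{and}\qquad [F',-q]\cap\{z\ge0\}.
\end{equation}
Those of the first kind are truncated pyramids of the starring of $K$ at $q$. Together with $K_+'$ and $[B,B']$ they dissect $K_+$. Those of the second kind are truncated pyramids of the starring of $K'$ at $-q$, and they dissect $K_+'\cup[B',\mu B]$. Thus the cuboids (\ref{layers}) meet face to face and fill $K_+$, except for the part of $[B,B']$ outside $[B',\mu B]$. We use their mirror images below $H$. The upper and lower cuboids induce the same subdivision of $\mu B$.

What is left of $K$ is the ring $\{(ry,z): y\in\partial B,\ (r,z)\in D\}$, where $D$ is the kite with vertices
$$(1,0),\quad(\lambda,z_1),\quad(\mu,0),\quad(\lambda,-z_1).$$
Since $\mu<\lambda<1$, this is a convex quadrilateral. The polygon $\partial B$ is a union of edges of $\cQ$. For each such edge $e$, set
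$$C_e=\{(ry,z): y\in e,\ (r,z)\in D\}.$$
On the planar cone spanned by $e$, the coordinate $r$ is a linear function. Therefore $C_e$ is a convex polytope bounded by two planes through the $z$-axis and one plane for each side of $D$, and it is a cuboid. Two of its facets are copies of $D$, which it shares with its neighbours in the ring. The other four are $[e,e']$, $[e',\mu e]$ and their mirror images. These are facets of the cuboids (\ref{layers}) and of their mirror images. So we have a mesh extending $\cQ$. It has $2|\cQ|$ cuboids outside the ring and at most $|\cQ|$ in the ring.
\end{proof}

\begin{lemma}\label{move}
Let $T$ be a patterned tetrahedron whose two marks are midpoints. Suppose that the two faces at one pure edge carry affine patterns of the same parity and that the other two faces are even. Then the quadrangulation extends to a mesh with at most $120$ cuboids.
\end{lemma}

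\begin{proof}
After an affine map, $T$ is regular. Consider the elementary move given by the plane $H$ through the first pure edge and the mark of the second. Reflection in $H$ exchanges the two affine patterns. Each of the other two faces meets $H$ in the median to its base. So its pattern is invariant and none of its quadrilaterals is cut by $H$. There are at most $40$ quadrilaterals, and Lemma~\ref{mirror} applies.
\end{proof}

\begin{proof}[Proof of the proposition]
Let $T=[b_0,b_1,w_0,w_1]$, where $b_0,b_1$ are black and $w_0,w_1$ are white. The pure edges are disjoint, so suitable weights take both marks to midpoints. We may therefore assume that they are midpoints.

The boundary of the four-dimensional cross-polytope is the join of two cycles of length four. An affine image of its Schlegel diagram gives black points $b_2,b_3$ and white points $w_2,w_3$ in the interior of $T$ such that the fifteen balanced tetrahedra
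\begin{equation}\label{schlegel}
T_{ij}=[b_i,b_{i+1},w_j,w_{j+1}],\qquad i,j\in\Z_4,\quad (i,j)\ne(0,0),
\end{equation}
triangulate $T$. The faces of $T$ belong to the four different tetrahedra $T_{01}$, $T_{03}$, $T_{10}$, $T_{30}$.

Give every interior triangle the affine even pattern. Then all marks are midpoints, all faces are even, and each $T_{ij}$ has at most one face that is not affine. Hence the two faces at one of its pure edges are affine. By Lemma~\ref{move}, each $T_{ij}$ has a mesh with at most $120$ cuboids extending its patterns. These meshes combine to a mesh of $T$.
\end{proof}

To pass from tetrahedra to solids, we use the following extension theorem (see Bing \cite[Section I.2]{Bing}): {\em every finite rectilinear simplicial complex in $\R^3$ is a subcomplex of a rectilinear triangulation of $\R^3$.} In particular, if $R$ is a finite union of $3$-polytopes, every triangulation of $\partial R$ extends without subdivision to a triangulation of $R$.

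\begin{lemma}\label{push}
Let $R$ be a finite union of $3$-polytopes whose boundary consists of convex polygons $F_1,\dots,F_m$ meeting face to face. Let $\cT$ be a triangulation of $R$ in which each $F_i$, possibly with subdivided sides, is starred at a relative interior point $p_i$. Then the $p_i$ can be moved to interior points $p_i'$ of $R$ such that $R$ is dissected into the pyramids $[F_i,p_i']$ and the tetrahedra of the moved complex, which is isomorphic to $\cT$. The sets $[F_i,p_i']\setminus F_i$ are pairwise disjoint and lie in the interior of $R$.
\end{lemma}

\begin{proof}
Near $p_1$, the set $R$ is a halfspace. So the union $S$ of the tetrahedra at $p_1$ is a ball, bounded by $F_1$ and the triangles opposite to $p_1$. An interior point $p_1'$ close to $p_1$ lies strictly on the inner side of the plane of each of these faces. Hence $S$ can be starred at $p_1'$. This starring consists of the moved tetrahedra and the pyramid $[F_1,p_1']$, which meets $\partial S$ only in $F_1$. Remove this pyramid and treat $p_2,\dots,p_m$ in turn in the same way.
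\end{proof}

From now on, let $\cQ$ satisfy (i) and (ii). If $P$ is a ball, the graph of $\cQ$ is bipartite, and we colour its vertices so that all edges are mixed. In general, colours are defined only locally, as follows. By (ii), the parity of the number of edges is a linear form on the subspace of $H_1(P;\Z_2)$ generated by the cycles of edges of $\cQ$. Extend it to $H_1(P;\Z_2)$. The extension defines a two-sheeted covering of $P$, possibly trivial, in which a closed edge path of $\cQ$ lifts to a closed path if and only if its length is even.

To {\em colour} a point now means to choose one of its two lifts. A path between coloured points is {\em pure} if it lifts to a path joining the chosen lifts, and {\em mixed} otherwise. By construction, the vertices of $\cQ$ can be coloured so that all edges of $\cQ$ are mixed, and we fix such a colouring. Over a convex subset of $P$ the covering is trivial. There we call the two sheets black and white and recover the earlier notions. Nothing below depends on which sheet is called black.

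A {\em frustum} is a projective image of a prism $F\times[0,1]$ over a quadrilateral. The images of $F\times\{0\}$ and $F\times\{1\}$ are its {\em ends}, and the remaining facets and edges are {\em lateral}. If $\ell$ is an affine function that is positive on $F$, then
\begin{equation}\label{frustum}
\{(y,z): y\in F,\ 0\le z\le \ell(y)\}
\end{equation}
is a frustum. To see this, put the origin in $F$ and apply $(y,z)\mapsto(y,z)/\ell(y)$. A pyramid over a quadrilateral with its apex cut off by a plane is also a frustum, since sending the apex to infinity gives a set of the form (\ref{frustum}).

A {\em tube} from $F$ to $G$ is a sequence of frusta with ends $F_{k-1}$ and $F_k$, $k=1,\dots,l$, where $F_0=F$, $F_l=G$, and consecutive frusta intersect exactly in their common end. Its lateral edges form four paths from the vertices of $F$ to those of $G$.

\begin{lemma}\label{tubes}
The members of $\cQ$ can be joined in pairs by tubes in $P$ with the following properties. A tube meets $\partial P$ only in the two quadrilaterals that it joins. Two frusta that are not consecutive in a tube have no common point outside $\partial P$. In each tube, one of the paths of lateral edges is pure.
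\end{lemma}

\begin{proof}
By (i), we can group the members of $\cQ$ into pairs. The extension theorem and Lemma~\ref{push} give pyramids $[F,p_F]$, $F\in\cQ$. The rest of $P$ is homeomorphic to $P$, so its interior is connected. Since the diagonals of $F$ cross, there are arbitrarily short vectors $e_1,\dots,e_4$ pointing from $p_F$ along the four edges of the pyramid with $e_1+e_3=e_2+e_4$. The points $p_F+e_i$ are the vertices of a parallelogram $F^*$ that separates $p_F$ from $F$ in the pyramid.

For each pair $F,G$, choose a smooth regular simple arc $\gamma:[0,1]\to P\setminus\partial P$ from $p_F$ to $p_G$ that meets the pyramids only in its endpoints. Let it leave $p_F$ along the normal of $F^*$ that points away from the pyramid, and let the reversed arc leave $p_G$ in the same manner. By general position, the arcs can be chosen pairwise disjoint.

Write $\Pi(u,v)=\{\alpha u+\beta v: |\alpha|,|\beta|\le1\}$. Choose continuous vector fields $u(s),v(s)$ with
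$$\det(u(s),v(s),\dot\gamma(s))>0$$
such that $\Pi(u(0),v(0))$ is a translate of $F^*$ and $\Pi(u(1),v(1))$ is a translate of $G^*$. For a fixed $d\ne 0$, the pairs $(u,v)$ with $\det(u,v,d)>0$ form a connected set. Hence each of the four admissible values of $(u(1),v(1))$ can be prescribed. Let $a$ be the vertex of $F$ that corresponds to $u(0)+v(0)$, and let $b$ be the vertex of $G$ that corresponds to $u(1)+v(1)$. Then $b$ can be any vertex of $G$. Since the edges of $G$ are mixed, we can choose $b$ so that the path formed by $[a,p_F]$, $\gamma$ and $[p_G,b]$ is pure.

We replace $\gamma$ by a polygonal arc with vertices $x_0=p_F,x_1,\dots,x_r=p_G$, and the fields by vectors $u_k,v_k$ with the same initial and final values, such that for $d_k=x_k-x_{k-1}$,
\begin{equation}\label{step}
u_k-u_{k-1}\in\R d_k,\qquad v_k-v_{k-1}\in\R d_k,\qquad \det(u_{k-1},v_{k-1},d_k)>0.
\end{equation}
To do so, fix $0<\theta<\pi/8$ such that $\det(u(s),v(s),d)>0$ for all $s$ and all unit vectors $d$ at an angle of at most $2\theta$ from $\dot\gamma(s)$. Take a fine partition of $[0,1]$. Write the chord of $\gamma$ over each interval as the sum of three vectors that make the angle $\theta$ with the chord and are permuted by the rotation through $2\pi/3$ about it. These are three consecutive vectors $d_k$, and they form a basis of $\R^3$. Expand the increments of $u$ and $v$ over the interval in this basis, and add the three components one at a time. This gives the first two conditions in (\ref{step}).

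The length of each component is at most the length of the increment times a constant depending only on $\theta$. So, as the partition is refined, the $u_k,v_k$ approach the original fields uniformly, and the third condition follows by compactness. Moreover, the polygonal arcs converge uniformly to $\gamma$, and their directions eventually stay within $2\theta$ of $\dot\gamma$. On parameter intervals of a fixed small length they are therefore strictly monotone in the direction of a tangent of $\gamma$. It follows that for a fine partition the arcs are simple and pairwise disjoint, lie in the interior of $P$, and meet the pyramids only in their endpoints.

For $\varepsilon>0$, set $E_k=x_k+\varepsilon\,\Pi(u_k,v_k)$ and consider the sequence
\begin{equation}\label{chain}
[F,F^*],\ [F^*,E_0],\ [E_0,E_1],\ \dots,\ [E_{r-1},E_r],\ [E_r,G^*],\ [G^*,G].
\end{equation}
Let $\varepsilon$ be small. The first two and the last two members are truncated pyramids. By (\ref{step}), corresponding vertices of $E_{k-1}$ and $E_k$ differ by positive multiples of $d_k$. So $[E_{k-1},E_k]$ is an affine image of a set of the form (\ref{frustum}). Also by (\ref{step}), both $\det(u_k,v_k,d_k)$ and $\det(u_k,v_k,d_{k+1})$ are positive for $0<k<r$. Hence the two frusta at $E_k$ lie on opposite sides of its plane. The same holds at $F^*$ and $G^*$, and, by the choice of $\dot\gamma(0)$ and $\dot\gamma(1)$, at $E_0$ and $E_r$. Thus (\ref{chain}) is a tube.

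As $\varepsilon\to0$, the first and last members of (\ref{chain}) stay fixed, while the others converge to $[F^*,p_F]$, the segments $[x_{k-1},x_k]$, and $[p_G,G^*]$. Each of these limits lies in the interior of $P$ and meets only its two neighbours. This gives the first two properties for small $\varepsilon$. The path of lateral edges that starts at $a$ ends at $b$. For a fine partition and small $\varepsilon$ it is homotopic in $P$ to the pure path chosen above, so it is pure.
\end{proof}

We can now construct the mesh. Take the tubes of Lemma~\ref{tubes} and cut each frustum into two cuboids along the image of the middle section $F\times\{1/2\}$. These cuboids belong to the mesh, and every member of $\cQ$ is a facet of one of them. Each lateral facet of a frustum is cut into two quadrilaterals. We call it a {\em domino}; it is a projective image of a square cut along a midline.

In each tube, the pure path now has an even number of edges. Colour its vertices so that these edges are mixed, and then colour the vertices of each cross-section alternately. This agrees with the given colours at both ends of the tube, and all edges of the cuboids are mixed.

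Let $R$ be the closure of the part of $P$ outside the tubes. Its boundary is the union of the dominoes. Disregarding the midline, star each domino at a relative interior point into six triangles, one for each edge in its boundary. Extend this to a triangulation of $R$ and apply Lemma~\ref{push}. Then $R$ is dissected into pyramids over the dominoes and the tetrahedra of a complex $\cT$. Colour the new vertices arbitrarily. Every boundary triangle of $\cT$ contains a mixed edge.

All tetrahedra of $\cT$ can be made balanced without changing its boundary. First, star each tetrahedron with four vertices of one colour at an interior point of the other colour. After that, every unbalanced tetrahedron has exactly one face with three vertices of the same colour, and this face is not in the boundary. Star each such face at a relative interior point of the other colour, and divide the two adjacent tetrahedra accordingly. The resulting tetrahedra are balanced, and their number has grown by a factor of at most $12$.

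Next, we choose patterns. A pyramid over a domino is a projective image of a right pyramid over a square cut along a midline. Put affine even patterns on the six lateral triangles of this right pyramid. The reflection in the plane through the apex and the midline preserves colours, since it exchanges vertices that are joined by two mixed edges. So it preserves the quadrangulation, and the plane cuts no quadrilateral. Lemma~\ref{mirror} gives a mesh of the right pyramid, and we carry patterns and mesh over to the pyramid over the domino. Every pure edge of a pyramid contains its apex. Therefore the choices made for different pyramids do not interfere.

Finally, choose arbitrary marks on the other pure edges of $\cT$, and arbitrary even patterns with the given marks on the other triangles of $\cT$. By the proposition, the patterns of every tetrahedron extend to a mesh. The meshes of the tetrahedra, the meshes of the pyramids and the halved frusta agree wherever they meet. Together they form a mesh of $P$ that extends $\cQ$, and Theorem~\ref{mesh} is proved.

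\section{Proof of Theorem \ref{size}}

The proof above gives no bound for the length of the tubes. We replace the tubes by chains of odd patterns and apply Theorem~\ref{mesh} only to finitely many fixed polytopes. Eppstein \cite{Eppstein} used the theorem of Thurston and Mitchell in a similar way. Here the patterns depend on continuous parameters, and the following lemma deals with these.

\begin{lemma}\label{odd}
There is an absolute constant $c_0$ such that the quadrangulation of every patterned tetrahedron with an even number of odd faces extends to a mesh with at most $c_0$ cuboids.
\end{lemma}

\begin{proof}
We begin with a remark. Suppose that the two faces at one pure edge of a balanced tetrahedron carry patterns of the same parity and with the same mark. On each of these faces, choose weights that make the pattern affine. The two choices have the same ratio on the common edge, so after scaling they define weights on the tetrahedron. Call a mark on the other pure edge {\em adapted} if these weights take it to the midpoint. If the other two faces are given any even patterns with the adapted mark, then Lemma~\ref{move} yields a mesh with at most $120$ cuboids.

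Now let $T=[b_0,b_1,w_0,w_1]$ be the given tetrahedron. We may assume that its marks are midpoints. We use the triangulation (\ref{schlegel}) and distinguish two cases.

First, suppose that the two faces at $[b_0,b_1]$ have the same parity. Then so do the two faces at $[w_0,w_1]$. If the faces at $[b_0,b_1]$ are odd, put affine odd patterns on $[b_0,b_1,w_2]$ and $[b_0,b_1,w_3]$. For $j=1,2,3$, give $[w_j,w_{j+1}]$ the mark that is adapted in $T_{0j}$. If the faces at $[w_0,w_1]$ are odd, do the same with the colours exchanged. Choose all remaining marks arbitrarily and put even patterns on all remaining triangles. Each $T_{ij}$ is then covered by the remark or by the proposition.

Second, suppose that there is exactly one odd face at each pure edge. Choose the notation so that the odd faces are $[b_0,b_1,w_1]\subset T_{01}$ and $[b_1,w_0,w_1]\subset T_{10}$. In the sequence
$$T_{01},\ T_{02},\ T_{32},\ T_{22},\ T_{23},\ T_{20},\ T_{10},$$
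consecutive tetrahedra share a triangle. These six triangles will be odd, and all other interior triangles will be even.

The five middle tetrahedra of the sequence contain no face of $T$ and neither of the edges $[b_1,b_2]$, $[w_1,w_2]$. Give all their faces affine patterns. Each of them is then bounded by $30$ quadrilaterals, and up to affine maps there are only finitely many such quadrangulations. By Theorem~\ref{mesh}, we can fix a mesh for each of them once and for all.

Give $[w_1,w_2]$ the mark adapted in $T_{01}$ and $[b_1,b_2]$ the mark adapted in $T_{10}$, and put even patterns on the remaining triangles. The remark applies to $T_{01}$ and $T_{10}$, and the proposition applies to the eight tetrahedra outside the sequence. In both cases the number of cuboids is bounded by an absolute constant.
\end{proof}

Take the given triangulation of $P$ and subdivide the diagonals of the quadrilaterals at their midpoints, one after another. Each subdivision is an elementary move in every tetrahedron that contains the diagonal. A tetrahedron has six edges, so at most $2^6t$ tetrahedra result. Now every member of $\cQ$ is starred at a relative interior point. By Lemma~\ref{push}, $P$ is dissected into pyramids over the members of $\cQ$ and the tetrahedra of a complex $\cT$. There are $|\cQ|\le 2t$ pyramids.

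Colour the vertices as in Section~1, with all edges of $\cQ$ mixed. Every boundary triangle of $\cT$ has a mixed edge, so we can make all tetrahedra balanced as before. Then $\cT$ has at most $12\cdot2^6t$ tetrahedra.

Consider the graph whose nodes are the pyramids and tetrahedra and whose edges are the triangles between them. It is connected. By (i), we can join the pyramids in pairs by paths in this graph. Call a triangle odd if these paths use it an odd number of times, and even otherwise. Then each tetrahedron has an even number of odd faces, and each pyramid has an odd number of odd lateral faces.

Represent each pyramid as a projective image of a fixed right pyramid over a square, and give its lateral faces the images of the affine patterns of the required parities. Counting the base, the right pyramid is bounded by an even number of quadrilaterals. Only finitely many quadrangulations of it arise in this way. By Theorem~\ref{mesh}, they all extend to meshes with at most $c_1$ cuboids, where $c_1$ is an absolute constant.

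Different pyramids have no common pure edge. So we can choose the remaining marks arbitrarily and put patterns of the required parities on the remaining triangles. Lemma~\ref{odd} applies to every tetrahedron. The resulting mesh of $P$ extends $\cQ$ and has at most $(2c_1+12\cdot 2^6c_0)\,t$ cuboids.

\section{Proof of Corollary \ref{square}}

Bern \cite{Bern} showed that every triangulation with $m$ triangles of the boundary of a polyhedral ball in $\R^3$ extends to a triangulation of the ball with $O(m^2)$ tetrahedra, with new vertices in the interior only. Draw a diagonal in each member of $\cQ$ and apply this with $m=2n$. Theorem~\ref{size} then gives a mesh with $O(n^2)$ cuboids.

Chazelle \cite{Chazelle} constructed, for every $k$, a polyhedral ball with $O(k)$ vertices, edges and faces such that every dissection of it into convex pieces has $\Omega(k^2)$ pieces. Triangulate its boundary with $O(k)$ triangles; their number is even. Cut each triangle into three quadrilaterals by joining its centroid to the midpoints of its sides. This gives a quadrangulation with an even number $n=O(k)$ of members, and every mesh extending it has $\Omega(n^2)$ cuboids.

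\end{document}
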